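\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\SU}{{\rm SU}_2}
\newcommand{\Uo}{{\rm U}_1}
\newcommand{\SL}{{\rm SL}_2\mathbb C}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}
\newcommand{\ff}{\mathfrak f}
\newcommand{\cs}{c_{\rm s}}
\newcommand{\ct}{c_{\rm t}}

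\begin{document}
\title[Scaling limit of random discrete pseudospherical surfaces]
{The scaling limit of random discrete pseudospherical surfaces and of the
integrable classical Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}
\begin{abstract}
We prove that discrete pseudospherical surfaces with independent uniformly
distributed data converge to a continuous random surface when the surface,
space and time are rescaled with exponents $1:2:3$. The same limit governs
spin transport in the integrable Heisenberg chain of Krajnik and Prosen at
infinite temperature, for every positive coupling. The limiting evolution
contains no noise: it is a measure preserving flow on Brownian paths in three
space. We determine it by a nonlinear d'Alembert formula for entire loops.
\end{abstract}
\maketitle

\section*{Introduction}
Surfaces of constant negative Gauss curvature (pseudospherical surfaces) in
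$\R^3$ have an integrable discretization, whose loop group description is due
to Bobenko and Pinkall \cite{BP}. A discrete pseudospherical surface
$f:\Z^2\to\R^3$ is the logarithmic derivative of an {\it extended frame} $F$
with respect to a spectral parameter. Its Gauss map is a discrete wave map
into $S^2$, for which $n+m$ is time and $n-m$ is space.

Following the smooth theory \cite{Kri,Toda}, Kobayashi \cite{Kob} obtained all
these surfaces by a {\it nonlinear d'Alembert formula} from two sequences of
angles, the potentials. One would like to know what the surface of a typical
pair of potentials looks like far from the initial data. Discrete wave maps
with random data were introduced by Brze\'zniak and Jendrej \cite{BJ}, who let
the lattice parameter tend to zero; wave maps with Brownian data are studied
in \cite{BLS,Bri}. Here the lattice parameter is fixed and time tends to
infinity.

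The edges of $f$ are the conserved spins of an integrable system with rotation
symmetry, and so the question belongs to a well-known problem of statistical
physics. In such systems spin is observed to spread over distances $t^{2/3}$,
with a two-point function close to that of the Kardar--Parisi--Zhang (KPZ)
class \cite{LZP,KP}. Kinetic theory explains the exponent by large solitons
\cite{GV,DGIV} and predicts that it is universal \cite{IDGVW}. On the other
hand, the distribution of the transported spin is not that of the KPZ class,
either in simulations of the classical chain of Krajnik and Prosen
\cite{KSIP,Tak} or in experiments on the quantum chain \cite{Ros}. The
universality class is described as unidentified in \cite{Anand}; see
\cite{UVGD,KUD} for recent physical theories. We know of no published proof
that a scaling limit exists in any such model.

In this paper we prove that the limit exists, and we identify it. For suitable
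constants $\cs,\ct$, the rescaled surface
\[
 \e f(N+j,N-j),\qquad N=\lfloor t/(\ct\e^3)\rfloor,\quad
 j=\lfloor x/(\cs\e^2)\rfloor,
\]
converges in law to a continuous field $\ff(t,x)$. The limit is the same for
all lattice parameters, and for the Krajnik--Prosen chain. The curve
$B=\ff(0,\cdot)$ is a Brownian motion in $\R^3$ and, in contrast with KPZ
growth, {\it the whole field $\ff$ is a function of $B$}. To find it, solve
$dE=zE\circ dB$ for complex $z$. There is exactly one normalized entire loop
$\Psi(t,x;z)$ which is aligned with $E$, in a sense defined in Section
\ref{sc:Pre}, and satisfies
\[
 \log\big\|E(x+t\re z;\,z)^{-1}\,\Psi(t,x;z)\big\|=O(|z|^\beta)
 \quad\text{for some }\beta<2.
\]
Then $\ff=\partial_z\Psi|_{z=0}$. The usual d'Alembert formula matches the
frame with the data at the feet of two characteristics, one for each pole of
the Lax pair. In the limit there is one characteristic for each value of
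$\re z$. Our main results are Theorems \ref{thm:dAlembert} and
\ref{thm:limit}.

The idea of the proof is as follows. For a nonreal spectral parameter $z$, the
frames at the lattice points lie near one geodesic of hyperbolic three space.
The distance between two frames is subharmonic in $z$. This forces the
position $h(z)$ of a frame along the geodesic to solve
$\Delta h=2h/(\im z)^2$ approximately. A comparison principle for this
equation gives both the tightness and the uniqueness of the limit. The
combination of subharmonicity with the avalanche principle comes from
Goldstein and Schlag \cite{GS}. The equation for $h$ plays the part of the
scattering relation of soliton gas theory. For the Toda lattice such a
relation was proved by Aggarwal \cite{Agg}, and the fluctuations of that
lattice were determined by Aggarwal and Nicoletti \cite{AN}.

Section \ref{sc:Pre} introduces a class of random frames and collects the
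estimates that we need. Section \ref{sc:Comp} contains the comparison
principle, and Section \ref{sc:Limit} the main theorems. In Section
\ref{sc:Exam} we check that our two examples belong to the class. The
estimates for products of independent matrices are proved in Appendix
\ref{sc:App}.

\section{Preliminaries}\label{sc:Pre}
We identify $\R^3$ with $\mathfrak{su}_2$ by the basis $-i\sigma_j$, where
$\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. Thus
$XY=-X\cdot Y+X\times Y$. A {\it loop} is a holomorphic map from a disc about
$0$, or from $\C$, to $\SL$ which is unitary at real points. The letters $c,C$
denote positive constants that may change from line to line.

\subsection{Random frames}
Take the lattice parameters of \cite{Kob} to be $p=q=2\kappa$ with
$0<\kappa<1$, and write the spectral parameter as $\lambda=e^\zeta$. The
increments $F(P)^{-1}F(P')$ of a discrete extended frame along the edges
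$P'-P=(1,0)$ and $(0,-1)$ then have the form
\begin{equation}\label{eq:step}
 \frac{1+\kappa\lambda^{\pm1}e}{\sqrt{1+\kappa^2\lambda^{\pm2}}}\,k
 =\exp\big(a(\pm\zeta)e\big)\,k,\qquad a(\zeta)=\arctan(\kappa e^\zeta),
\end{equation}
where $e$ is an off-diagonal unit vector and $k$ lies in the diagonal group
$\Uo$.

More generally, let $G$ be $\Uo$ or $\SU$. Let $a$ be holomorphic near $0$ and
real on the real axis, with $a_1=a'(0)>0$ and $a_2=a''(0)>0$. If $G=\Uo$,
assume that $0<a(0)<\pi/2$. A {\it $\pm$ step} is a random loop distributed as
\[
 k\exp\big(a(\pm\zeta)\,i\sigma_1\big)k',
\]
where $k,k'$ are independent and uniform in $G$. Equivalently it is
$\exp(a(\pm\zeta)e)k$, where $e$ is uniform in the circle or sphere
$\ad(G)(i\sigma_1)$ and independent of $k$. A lattice path is {\it monotone}
if its edges are $(1,0)$ or $(0,-1)$. We write $P\preceq Q$ if such a path
leads from $P$ to $Q$.

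\begin{Definition}
A {\it random frame} is a family of random loops $F(P)=F(P;\zeta)$,
$P\in\Z^2$, on a fixed small disc, with the following properties.
\begin{itemize}
\item[(F1)] Along every monotone path the increments are independent. They are
$+$ steps on the edges $(1,0)$ and $-$ steps on the edges $(0,-1)$.
\item[(F2)] The joint law of all increments is invariant under translations.
\item[(F3)] $F(0,0)$ is a constant loop, uniform in $\SU$ and independent of
the increments.
\end{itemize}
Its {\it surface} is $f=(\partial_\zeta F)F^{-1}|_{\zeta=0}$.
\end{Definition}

Put $\cs=\frac23a_1^2$ and $\ct=\frac43a_1a_2$. For $(t,x)\in\R^2$ let
$P=(N+j,N-j)$, where $N=\lfloor t/(\ct\e^3)\rfloor$ and
$j=\lfloor x/(\cs\e^2)\rfloor$, and define
\begin{equation}\label{eq:scaling}
 \Psi_\e(t,x;z)=F(P;\e z)F(P;0)^{-1},\qquad
 f_\e(t,x)=\partial_z\Psi_\e(t,x;0)=\e f(P).
\end{equation}
By (F3), $F(P;0)$ is uniform in $\SU$ and independent of the increments, for
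every $P$. Hence by (F2) the increments of $f_\e$ and of $\Psi_\e$ are
stationary under lattice translations. We always write $z=s+iy$.

\subsection{Distances between loops}
For $A,B\in\SL$ put $d(A,B)=\log\|A^{-1}B\|$, with the operator norm. This is
half the distance between the corresponding points of the hyperbolic space
$\SL/\SU$. Put
\[
 [A_1|A_2|A_3]=d(A_1,A_2)+d(A_2,A_3)-d(A_1,A_3)\ge0,
\]
and let $[A_1,A_2,A_3]$ be the minimum of this quantity over all orderings.

\begin{Lemma}\label{lem:geom}
Let $L\ge2$.
\begin{enumerate}
\item If $[X|A|Y]\le L$ and $[X|B|Y]\le L$, then
\[
 0\le d(A,B)-|d(X,A)-d(X,B)|\le L+C.
\]
In particular, if $[X|A_i|Y]\le L$ for $i=1,2,3$, then
$[A_1,A_2,A_3]\le2L+C$.
\item If $[X|A|B]\le L$, $[A|B|Y]\le L$ and $d(A,B)\ge2L$, then
\[
 d(X,Y)+d(A,B)=d(X,B)+d(A,Y)+O(e^{-2L}).
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (1) follows from the triangle inequality and the four-point inequality of
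hyperbolic space \cite[III.H.1]{BH},
\[
 d(A,B)+d(X,Y)\le\max\{d(X,A)+d(B,Y),\ d(X,B)+d(A,Y)\}+C.
\]
Part (2) is the avalanche principle of \cite{GS} for three matrices. Let
$T_1=X^{-1}A$, $T_2=A^{-1}B$, $T_3=B^{-1}Y$ and $\mu=\|T_2\|\ge e^{2L}$. There
are unit vectors $u,v$ with $\|T_2-\mu uv^*\|=\mu^{-1}$. The hypotheses give
$|T_1u|\ge\frac12e^{-L}\|T_1\|$ and $|v^*T_3|\ge\frac12e^{-L}\|T_3\|$.
Therefore the norms of $T_1T_2$, $T_2T_3$ and $T_1T_2T_3$ are $\mu|T_1u|$,
$\mu|v^*T_3|$ and $\mu|T_1u||v^*T_3|$, with relative errors at most
$4e^{2L}\mu^{-2}$. Now take logarithms.
\end{proof}

For loops we write $d_z(A,B)=d(A(z),B(z))$, and we use the subscript in the
same way for brackets. The function $z\mapsto d_z(A,B)$ is continuous,
nonnegative and {\it subharmonic}. It vanishes on the real axis and is
invariant under $z\mapsto\bar z$. It does not change when $A$ or $B$ is
multiplied on the right by a constant unitary matrix. The maximum principle in
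a half-disc with real centre $s_0$ gives
\begin{equation}\label{eq:half}
 d_z(A,B)\le C\,\frac{|y|}{r}\sup_{|z'-s_0|\le r}d_{z'}(A,B)
 \qquad(|z-s_0|\le r/2).
\end{equation}

\begin{Definition}
A random loop $A$ is {\it aligned} with a family of random loops $E(x)$ if
there are $c,C$ such that
$\Prob\big([A,E(x),E(x')]_z>L\big)\le Ce^{-cL}$ for all $z,x,x'$ and $L>0$.
\end{Definition}

\subsection{Estimates along monotone paths}
Let $B$ be a standard two-sided Brownian motion in $\R^3$ with $B(0)=0$. Its
{\it Brownian frame} is the family of entire loops defined by the Stratonovich
equation
\begin{equation}\label{eq:E}
 dE(x;z)=z\,E(x;z)\circ dB(x),\qquad E(0;z)=\id.
\end{equation}
In distances and brackets we abbreviate $F(P)$ to $P$. The next proposition is
proved in Appendix \ref{sc:App}.

\begin{Proposition}\label{prop:static}
For a random frame the following hold, uniformly for $\zeta$ in a small disc
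about $0$ and for $L>0$.
\begin{enumerate}
\item If $P\preceq P'\preceq P''$, then
$\Prob([P|P'|P'']_\zeta>L)\le Ce^{-cL}$.
\item There is a function $\Gamma(\zeta)=\cs(\im\zeta)^2\Theta(\zeta)$, with
$\Theta$ smooth and $\Theta(\zeta)=1+2(a_2/a_1)\re\zeta+O(|\zeta|^2)$, with the
following property. If $P'-P=(n,-m)$ with $n,m\ge0$, then with probability at
least $1-Ce^{-cL}$,
\[
 |d_\zeta(P,P')-n\Gamma(\zeta)-m\Gamma(-\zeta)|
 \le L\big(1+|\im\zeta|\sqrt{n+m}\big)+C(n+m)|\im\zeta|^{600}.
\]
\item Consider a monotone path of length $n$ and a disc of radius $r$ on which
$|\im\zeta|\le4r$. With probability at least $1-Ce^{-cL}$, we have
$d_\zeta(P,P')\le Cnr^2+L$ for all $P,P'$ on the path and all $\zeta$ in the
disc.
\item As $\e\to0$, the pair $(f_\e(0,\cdot),\Psi_\e(0,\cdot))$ converges in
law to $(B,E)$, locally uniformly in $(x,z)$.
\end{enumerate}
\end{Proposition}

Any three lattice points satisfy $Q_-\preceq P_i\preceq Q_+$ for suitable
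$Q_\pm$. So part (1) and Lemma \ref{lem:geom}(1) give
\begin{equation}\label{eq:aligned}
 \Prob([P_1,P_2,P_3]_\zeta>L)\le Ce^{-cL}
 \qquad\text{for all }P_1,P_2,P_3\in\Z^2,
\end{equation}
whether or not the points lie on a monotone path.

\section{A comparison principle}\label{sc:Comp}
In this section we estimate a loop $A$ which is aligned with a family $E(x)$
that has independent increments. No independence between $A$ and $E$ is
assumed.

\subsection{Two cases}
For $0<\theta<1$ put $c_\theta=(2-\theta-\theta^2)/6$ and
\[
 w_\theta(z)=(1+y)^{1+\theta}+c_\theta(1+y)|z+i|^\theta\qquad(y\ge0).
\]
Since $\Delta(y|z|^\theta)=\theta(\theta+2)y|z|^{\theta-2}$, we have
\begin{equation}\label{eq:super}
 y^2\Delta w_\theta\le(2-3c_\theta)w_\theta,\qquad
 y^2\Delta|z+i|^{1/2}\le\tfrac14|z+i|^{1/2}.
\end{equation}
We treat two cases together. The first will give tightness and the second
uniqueness.

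\smallskip
\noindent{\it Case I.} Here $\e$ is small, $R=\e^{-3/5}$ and
$\mathcal X=\cs\e^2\Z$. We take $t=\pm1$ and
\[
 E(x)=\Psi_\e(0,x),\quad A=\Psi_\e(t,0),\quad
 \gamma=y^2\big(\Theta(\e z)+\Theta(-\e z)\big),\quad w=w_{9/10}.
\]

\noindent{\it Case II.} Here $R=\infty$, $\mathcal X=\R$ and $t=0$. The $E(x)$
are random entire loops such that $E(0)^{-1}E(x)$ is a Brownian frame, and $A$
is any random entire loop aligned with $E$. We take $\gamma=2y^2$ and
$w=|z+i|^{1/2}+\delta w_\theta$, where $0<\delta\le1$.

\smallskip
Constants below do not depend on $\e$ or $\delta$. In both cases $A$ is
aligned with $E$; in Case I this is \eqref{eq:aligned}. We abbreviate $E(x)$
to $x$. For points of $\mathcal X$ and $|z|\le3R$ the following hold.
\begin{itemize}
\item[(C1)] The families of distance functions inside intervals with disjoint
interiors are independent, and their laws are invariant under translations.
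\item[(C2)] $\Prob([x|x'|x'']_z>L)\le Ce^{-cL}$ for $x\le x'\le x''$.
\item[(C3)] $\Prob\big(|d_z(x,x+\ell)-\ell\gamma(z)|>L(1+|y|\sqrt\ell)\big)
\le Ce^{-cL}$. In Case I we assume here that $\ell\le\e^{-200}$.
\item[(C4)] For an interval of length $\ell$ and a disc of radius $r$ in
$\{|y|\le4r\}$, the supremum of $d_z(x,x')$ exceeds $C\ell r^2+L$ with
probability at most $Ce^{-cL}$.
\end{itemize}
Property (C1) is clear. In Case I the others are Proposition
\ref{prop:static}(1)--(3). They pass to Case II by part (4) of that
proposition.

For $y>0$ and $|z|\le3R$ we also have
\begin{equation}\label{eq:weights}
\begin{gathered}
 \gamma\ge cy^2,\qquad |\nabla^k\gamma|\le Cy^{2-k}\quad(0\le k\le3),\\
 (1+y)|\nabla w|\le Cw,\qquad w\ge c\big((1+|z|)^{1/2}+|t|y^{5/3}\big),
\end{gathered}
\end{equation}
and
\begin{equation}\label{eq:barrier}
 y^2\Big(\frac{\Delta\gamma}{\gamma}\,w-\Delta w\Big)\ge cw,\qquad
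 |t|\,y^2|\partial_s\gamma|\le Cw.
\end{equation}
Indeed, in Case I the smooth function $\Theta(\zeta)+\Theta(-\zeta)$ is even.
Thus $y^2\Delta\gamma/\gamma=2+O(\e^2R^2)$ and
$y^2|\partial_s\gamma|\le C\e^2y^4|z|\le C\e^2R^{31/10}w\le Cw$. The rest
follows from \eqref{eq:super} and the definitions.

\subsection{The comparison principle}
Let $\Omega_r=\{|z|\le r,\ y\ge0\}$ and
\[
 \Phi(z)=d_z\big(A,E(ts)\big).
\]

\begin{Theorem}\label{thm:comparison}
In both cases, for every $q$ and every integer $K\ge1$, the event
\begin{equation}\label{eq:touch}
 \Phi\le(K+1)w\ \text{ on }\Omega_{2R},\qquad
 \Phi(z_1)\ge Kw(z_1)\ \text{ for some }z_1\in\Omega_R
\end{equation}
has probability at most $C_qK^{-q}$.
\end{Theorem}
\begin{proof}
We may assume that $K$ is large. Let $y_*<1/4$ be a small constant, chosen in
Step 1. Cover $\Omega_R$ by two kinds of sets. The first are the rectangles
$|s-s_0|\le1/4$, $0\le y\le y_*$, with $z_0=s_0\in\frac12\Z$. The second are
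the discs $|z-z_0|\le y_0/8$, where $z_0=s_0+iy_0$ lies in a square lattice of
mesh $y_*/16$ and $y_0\ge y_*$. Only centres with $|z_0|\le R+1$ are needed.
For each set put
\[
 D=Kw(z_0)\ge cK(1+|z_0|)^{1/2},\qquad L=D^{1/1000}.
\]
Call an event {\it likely} if its complement has probability $O(D^{-q})$ for
every $q$. We assume \eqref{eq:touch}, with $z_1$ in the given set, together
with some likely events, and we reach a contradiction. Summing over $z_0$ then
proves the theorem.

\smallskip
{\it Step 1. Rectangles.} By (C4), it is likely that
$|\Phi(z)-d_z(A,E(ts_0))|\le L$ for $|z-s_0|\le1$. On the upper half of this
disc $Kw$ is comparable to $D$. So \eqref{eq:half} gives
$cD\le\Phi(z_1)\le Cy_*D+L$, which is false if $y_*$ is small and $K$ is large.

\smallskip
{\it Step 2. Discs: the height function.} Let $\D_r$ be the disc of radius
$ry_0$ about $z_0$. On $\D_{1/2}$, $Kw$ is comparable to $D$ and $\gamma$ to
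$y_0^2$. In Case I we have $\Phi\le C\e^{-3}$ by counting edges, so we may
assume $D\le C\e^{-3}$. Put
\[
 M=D+|t|y_0^3\le CD^{9/5},\qquad \eta=L^5\sqrt M=o(D).
\]
Choose points $x_i=x_0+i\ell$ of $\mathcal X$, $0\le i\le n$, with
$\ell y_0^2\in[L^3,2L^3]$, such that $x_0$ and $x_n$ are within $\ell$ of
$ts_0-C_1M/y_0^2$ and $ts_0+C_1M/y_0^2$. Here $C_1$ is a large constant. Note
that $n\le M$ for large $K$.

By (C4), it is likely that all distances inside each $[x_i,x_{i+1}]$ are at
most $CL^3$ on $\D_{1/2}$. Then all distances among $A,x_0,\dots,x_n$ are
$O(M)$ on $\D_{1/2}$, and
\begin{equation}\label{eq:round}
 \Phi(z)=d_z(A,x_i)+O(L^3)\qquad\text{if }x_i\le ts<x_{i+1}.
\end{equation}
Let $\mathcal N$ be the set of $z\in\D_{1/2}$ at which one of the inequalities
\begin{gather*}
 [A,x_0,x_n]_z\le L,\qquad [x_i|x_j|x_k]_z\le L,\\
 |d_z(x_i,x_j)-(x_j-x_i)\gamma|\le L\big(1+y\sqrt{x_j-x_i}\big)
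\end{gather*}
fails for some $i\le j\le k$. The expected area of $\mathcal N$ is at most
$Cn^3e^{-cL}y_0^2$. So it is likely that its area is at most $D^{-30}y_0^2$.

Put $h=d(x_0,A)$ and $h'=d(A,x_n)$. Off $\mathcal N$, the point $A$ is within
$CD$ of the point $x_i$ in \eqref{eq:round}, which is at distance at least
$cC_1M$ from both ends. Hence $x_0x_n$ is the longest side of the triangle
$x_0,A,x_n$, and $[x_0|A|x_n]\le L$. By Lemma \ref{lem:geom}(1), off
$\mathcal N$ we have
\begin{equation}\label{eq:tree}
 0\le d(A,x_j)-|h-d(x_0,x_j)|\le2L\qquad(0\le j\le n).
\end{equation}
In particular, with $g_0=(ts-x_0)\gamma$,
\begin{equation}\label{eq:height}
 \Phi=|h-g_0|+O(\eta),\qquad h+h'=(x_n-x_0)\gamma+O(\eta)
 \qquad\text{off }\mathcal N.
\end{equation}

\smallskip
{\it Step 3. Smoothing.} Let $\hat u$ and $\bar u$ be the convolutions of a
function $u$ with nonnegative radial mollifiers of radii $D^{-3}y_0$ and
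$\rho=D^{-6}y_0$. If $u=O(M)$, then the set $\mathcal N$ contributes $o(1)$ to
$\hat u$, $\bar u$ and $y_0^2\Delta\bar u$.

By subharmonicity, $\hat h-h\ge0$ and $\hat h'-h'\ge0$. By \eqref{eq:height},
the sum of these two differences is $O(\eta)$ on
$\D_{1/3}\setminus\mathcal N$, and so each of them is. Moreover $\hat h$
varies by $O(MD^{-3})=o(1)$ over distances $\rho$. Therefore
\begin{equation}\label{eq:osc}
 h(z')=\bar h(z)+O(\eta)\qquad
 (z\in\D_{1/4},\ |z'-z|\le\rho,\ z'\notin\mathcal N).
\end{equation}
It follows that $|\bar h-g_0|\le(K+1)w+O(\eta)$ on $\D_{1/4}$. Next use
\eqref{eq:round} at $z_1$, and bound the subharmonic function $d(A,x_i)$ by
its average at scale $\rho$. With \eqref{eq:tree} and \eqref{eq:osc} this gives
$|\bar h-g_0|(z_1)\ge Kw(z_1)-O(\eta)$.

Reversing the order of the $x_i$, and replacing $(t,x)$ by $(-t,-x)$,
exchanges $h$ and $h'$. By \eqref{eq:height} it changes the sign of
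$\bar h-g_0$, up to $O(\eta)$. The rest of the proof applies to either order,
so we treat only the positive sign. With $g=g_0+Kw$ we then have
\begin{equation}\label{eq:contact}
 \bar h-g\le CD/K+O(\eta)\ \text{ on }\D_{1/4},\qquad
 (\bar h-g)(z_1)\ge-O(\eta).
\end{equation}

\smallskip
{\it Step 4. A lower bound for the Laplacian.} Let $c_1$ be a small constant,
chosen in Step 6. Let $j(z)$ be the largest $j$ with
$j\ell\gamma(z)\le g(z)-2c_1D$. This function is deterministic, and
$0<j(z)<n$ on $\D_{1/4}$ because $C_1$ is large. Define
\[
 U=\{z\in\D_{1/4}:\bar h>g-c_1D\},\qquad
 H_i=d(x_i,x_{i+2})-d(x_{i+1},x_{i+2}).
\]
Off $\mathcal N$, consecutive points $x_i$ are at distance at least $cL^3$.
Apply Lemma \ref{lem:geom}(2) to $x_i,x_{i+1},x_{i+2},x_n$ and sum over $i$.
For $j<n$ we get
\begin{equation}\label{eq:telescope}
 d(x_0,x_n)-d(x_j,x_n)=\sum_{i<j}H_i+O(ne^{-L})\qquad\text{off }\mathcal N.
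\end{equation}
Fix $z\in U$ and put $j=j(z)$. At the points $z'$ in \eqref{eq:osc} we have
$h-d(x_0,x_j)\ge c_1D/2$. There \eqref{eq:tree} and $[x_0|A|x_n]\le L$ give
\[
 [x_0|x_j|A]\le2L,\qquad [x_j|A|x_n]\le3L,\qquad d(x_j,A)\ge c_1D/2.
\]
Lemma \ref{lem:geom}(2) for $x_0,x_j,A,x_n$ and \eqref{eq:telescope} now show
that at these points
\[
 h=d(x_j,A)+\sum_{i<j}H_i+O(ne^{-L}).
\]
Both sides are $O(M)$ on $\mathcal N$. Integrate this identity against the
Laplacian of the mollifier centred at $z$. As $d(x_j,A)$ is subharmonic, we
obtain
\begin{equation}\label{eq:laplace}
 \Delta\bar h(z)\ge\sum_{i<j(z)}\Delta\bar H_i(z)-y_0^{-2}\qquad(z\in U).
\end{equation}
The right-hand side does not involve $A$.

\smallskip
{\it Step 5. Averaging.} We first compute the mean of $H_i$, which does not
depend on $i$. Fix $z\in\D_{1/2}$ and continue the sequence $x_i$ up to
$n'=\lceil D^{50}\rceil$; this stays in the range of (C3). It is likely that
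\eqref{eq:telescope} holds at $z$ with $n'$ in place of $n$ and $j=n'-1$. All
its terms have second moments polynomial in $D$. Taking expectations and using
(C3), we get
\[
 \Ex H_i(z)=\ell\gamma(z)+O\big(L^{3/2}/\sqrt{n'}\big)
 =\ell\gamma(z)+O(D^{-20}).
\]
Together with \eqref{eq:weights}, this gives
\begin{equation}\label{eq:mean}
 \sum_{i<j(z)}\Ex\,\Delta\bar H_i(z)=j(z)\ell\,\Delta\gamma(z)+O(y_0^{-2}).
\end{equation}

The fluctuations are removed by the potential $Z=\sum_iZ_i$, where
\[
 Z_i(z)=\frac1{2\pi}\int_{\D_{1/4}\cap\{j(z')>i\}}
 \log\frac{|z-z'|}{y_0}\,\big(\Delta\bar H_i-\Ex\Delta\bar H_i\big)(z')\,d^2z'.
\]
A nonnegative subharmonic function $u$ on $\D_{1/2}$ has Riesz mass at most
$C\sup u$ in $\D_{1/3}$. The mollification of $|\log(|z-\cdot|/y_0)|$ is
$O(\log D)$ there. Each $H_i$ is a difference of two such functions $u$. So
(C4) shows that $Z_i(z)$ has $L^q$ norm at most $C_qL^4$ for $z\in\D_{1/4}$.

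The $Z_i(z)$ are centred. By (C1), those with even $i$ are independent, and so
are those with odd $i$. By the Marcinkiewicz--Zygmund inequality $Z(z)$ has
$L^q$ norm at most $C_qL^4\sqrt n$, and hence $|Z(z)|\le\eta$ is likely. On the
likely event of Step 2 we have $y_0|\nabla Z|\le D^C$. A union bound over a
grid of polynomial size shows that it is likely that
\begin{equation}\label{eq:Z}
 |Z|\le2\eta\qquad\text{on }\D_{1/4}.
\end{equation}

\smallskip
{\it Step 6. The maximum principle.} We have
$j(z)\ell=(g-2c_1D)/\gamma+O(\ell)$. By \eqref{eq:barrier},
\[
 \frac{\Delta\gamma}{\gamma}\,g-\Delta g
 =K\Big(\frac{\Delta\gamma}{\gamma}\,w-\Delta w\Big)-2t\,\partial_s\gamma
 \ge cD/y_0^2.
\]
If $c_1$ is small and $K$ is large, \eqref{eq:laplace} and \eqref{eq:mean}
therefore give $\Delta(\bar h-Z-g)\ge4c_2D/y_0^2$ on $U$, in the sense of
distributions, for a constant $c_2>0$. So the continuous function
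\[
 u=\bar h-Z-g-c_2D|z-z_1|^2/y_0^2
\]
is subharmonic on $U$. By \eqref{eq:contact} and \eqref{eq:Z}, $z_1\in U$ and
$u(z_1)\ge-O(\eta)$. At a point of $\partial U$, either $\bar h=g-c_1D$, or
the point lies on $\partial\D_{1/4}$ and $|z-z_1|\ge y_0/8$. In both cases
$u\le-cD$ for large $K$. Since $\eta=o(D)$, this contradicts the maximum
principle.
\end{proof}

\subsection{The frame along the time axis}
\begin{Theorem}\label{thm:apriori}
For a random frame and $N\ne0$, put
$J(\zeta)=\lfloor2(a_2/a_1)N\re\zeta\rfloor$ and
\[
 K_N=\sup_{|\zeta|\le c|N|^{-2/15}}
 \frac{d_\zeta\big((N,N),(J(\zeta),-J(\zeta))\big)}
 {(1+|N|^{1/3}|\zeta|)^{19/10}}.
\]
Then every moment of $K_N$ is bounded uniformly in $N$. Moreover, for every
$q\ge1$,
\begin{equation}\label{eq:moments}
 \Ex|f(N+j,N-j)|^q\le C_q\big(|N|^{1/3}+|j|^{1/2}\big)^q.
\end{equation}
\end{Theorem}
\begin{proof}
For bounded $N$ the variable $K_N$ is bounded. For large $|N|$, define $\e$ by
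$\ct\e^3|N|=1$ and consider Case I with $t=\operatorname{sgn}N$. The numerator
in $K_N$ is $\Phi(\zeta/\e)$, and $w\le C(1+|z|)^{19/10}$. So it suffices to
bound the moments of the finite variable $K^*=\sup_{\Omega_{2R}}\Phi/w$.
Distinguishing the integer part of $K^*$ and using Theorem
\ref{thm:comparison}, we get
\begin{equation}\label{eq:split}
 \Prob(K^*>K)\le C_qK^{-q}+
 \Prob\Big(\sup_{\Omega_{2R}\setminus\Omega_R}\Phi/w>K\Big).
\end{equation}

Let $|z|\le3R$ and $x=\cs\e^2j$ with $|x|\le3R$. Choose $Q_\pm$ at lattice
distance $O(\e^{-3})$ from the origin, such that $Q_-\preceq P\preceq Q_+$ for
$P=(N,N)$ and for $P=(j,-j)$. By Proposition \ref{prop:static}(2), the
distances from $Q_-$ to these two points differ, up to fluctuations, by
\[
 N\big(\Gamma(\e z)-\Gamma(-\e z)\big)-x\gamma
 =(ts-x)\gamma+O(\e^2y^2|z|^3).
\]
If $|ts-x|\le4/R$, this is $O(\e^{-2/5}|y|)$. Hence, by Proposition
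\ref{prop:static}(1), (2) and Lemma \ref{lem:geom}(1), the variable
$d_z(A,x)/(1+\e^{-1/2}|y|)$ has a uniformly bounded exponential moment. By the
submean inequality and Jensen's inequality, so does its supremum over a disc
of radius $1/R$ whose centre satisfies $|ts-x|\le2/R$. Polynomially many such
discs and points $x$ account for all values of $\Phi$ on $\Omega_{2R}$.
Outside $\Omega_R$ we have
\[
 w\ge c(1+y)R^{9/10}\ge c\,\e^{-1/25}(1+\e^{-1/2}y).
\]
The last term of \eqref{eq:split} is thus at most
$\e^{-C}\exp(-cK\e^{-1/25})\le C_qK^{-q}$. This proves the first claim.

With Proposition \ref{prop:static}(3), it follows that the supremum of
$d_\zeta((N,N),(0,0))$ over $|\zeta|\le c|N|^{-1/3}$ has bounded moments. Since
$d_{iy}(P,P')=y|f(P)-f(P')|+O(y^2)$ as $y\downarrow0$, \eqref{eq:half} gives
\eqref{eq:moments} for $j=0$. Along a monotone path $f$ is a martingale with
bounded increments, see \eqref{eq:increment}. This and stationarity give
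\eqref{eq:moments} in general.
\end{proof}

\section{Nonlinear d'Alembert formula for the scaling limit}\label{sc:Limit}
\subsection{The main theorems}
Let $B$ and $E$ be as in \eqref{eq:E}.

\begin{Theorem}\label{thm:dAlembert}
For each $(t,x)\in\R^2$ there is a random entire loop $\Psi(t,x)$, measurable
with respect to $B$, such that
\begin{enumerate}
\item[(i)] $\Psi(t,x;0)=\id$;
\item[(ii)] $\Psi(t,x)$ is aligned with $E$;
\item[(iii)] almost surely, as $z\to\infty$,
\[
 \log\big\|E(x+t\re z;\,z)^{-1}\Psi(t,x;z)\big\|=O(|z|^{19/10}).
\]
\end{enumerate}
Conversely, let $A$ be a random entire loop on any probability space carrying
$B$. If $A$ satisfies {\rm(i)}, {\rm(ii)}, and {\rm(iii)} with some exponent
$\beta<2$ in place of $19/10$, then $A=\Psi(t,x)$ almost surely.
\end{Theorem}

\begin{Theorem}\label{thm:limit}
The field $\ff(t,x)=\partial_z\Psi(t,x;0)$ has a continuous version. For every
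random frame, $f_\e$ converges to $\ff$ in law, locally uniformly on $\R^2$,
as $\e\to0$. All joint moments converge as well.
\end{Theorem}

\begin{proof}[Proof of Theorems \ref{thm:dAlembert} and \ref{thm:limit}]
Random frames exist by Section \ref{sc:Exam}. Take any of them, and a
countable set $\mathcal T$ with $\mathbb Q\subset\mathcal T\subset\R$.

{\it Limit points.} The jumps of $f_\e$ are $O(\e)$. By \eqref{eq:moments},
stationarity and Kolmogorov's criterion, the fields $f_\e$ are tight, with
continuous limit points and uniformly integrable moments. For fixed $t$,
Theorem \ref{thm:apriori} and Proposition \ref{prop:static}(3) show that the
supremum of $\|\Psi_\e(t,0;z)\|$ over any fixed disc is tight. By Montel's
theorem $\Psi_\e(t,0)$ is tight. By stationarity, Proposition
\ref{prop:static}(4) applies to $\Psi_\e(t,0)^{-1}\Psi_\e(t,\cdot)$.

Thus every sequence $\e\to0$ has a subsequence along which
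$(f_\e,(\Psi_\e(t,\cdot))_{t\in\mathcal T})$ converges in law. Denote such a
limit point by $(\ff,\Psi)$. It has the following properties, for
$t\in\mathcal T$ and $x\in\R$.
\begin{itemize}
\item $\ff(t,x)=\partial_z\Psi(t,x;0)$.
\item $\ff(t,x+\cdot)-\ff(t,x)$ is a Brownian motion, and its Brownian frame
is $\Psi(t,x)^{-1}\Psi(t,x+\cdot)$. We write $B=\ff(0,\cdot)$ and
$E=\Psi(0,\cdot)$.
\item $\Psi(t,x)$ satisfies (i)--(iii), and the constants in (ii) do not
depend on $(t,x)$.
\end{itemize}
Indeed, (ii) is the limit of \eqref{eq:aligned}. Since $2a_2/a_1=\ct/\cs$,
property (iii) follows from Theorem \ref{thm:apriori}, stationarity and
Fatou's lemma.

{\it Uniqueness.} Let $A$ be as in the converse statement for a point $(t,x)$
with $t\in\mathcal T$. Suppose that a limit point $(\ff,\Psi)$ with the same
$B$ is defined on the same space. We claim that $A=\Psi(t,x)$ almost surely.

First, $A$ is aligned with $\Psi(t,x+\cdot)$. To see this, fix a nonreal $z$,
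and let $A'$ be $A$ or one of the loops $\Psi(t,x')$. By (C3), as
$X\to\infty$,
\[
 d_z(E(-X),E(X))/X\to4y^2,\qquad d_z(A',E(\pm X))/X\to2y^2
\]
in probability. So with probability tending to one, the longest side of this
triangle is opposite $A'$. By (ii), $[E(-X)|A'|E(X)]_z\le L$ with probability
at least $1-Ce^{-cL}-o(1)$. Lemma \ref{lem:geom}(1) now gives the alignment.

We are therefore in Case II for the family $\Psi(t,x+\cdot)$, with
$\Phi(z)=d_z(A,\Psi(t,x))$. We may assume $\beta\ge19/10$. By (iii) for both
loops, $\Phi=O(|z|^\beta)$. By \eqref{eq:half} this improves to
$\Phi=O\big(y(1+|z|)^{\beta-1}\big)$ for $y\ge0$. With $\theta=\beta-1$, the
variable
\[
 K_\delta^*=\sup_{y\ge0}\frac{\Phi}{|z+i|^{1/2}+\delta w_\theta}
\]
is thus finite almost surely. Theorem \ref{thm:comparison} gives
$\Prob(K^*_\delta>K)\le C/K$, uniformly in $\delta$. Letting
$\delta\downarrow0$, we find that $\Phi=O(|z|^{1/2})$ almost surely. Now let
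$r\to\infty$ in \eqref{eq:half}. We get $\Phi\equiv0$. So the entire function
$A^{-1}\Psi(t,x)$ is bounded, and by (i) it equals $\id$. This proves the
claim.

{\it Conclusion.} Take two limit points, possibly from different random
frames. Couple them so that they have the same $B$ and are conditionally
independent given $B$. By the claim their loops agree almost surely at every
$(t,x)\in\mathcal T\times\R$, and by continuity their fields $\ff$ agree.
Hence there is only one limit point. Since two conditionally independent
copies of it coincide, it is a measurable function of $B$. In particular it is
defined on every probability space carrying $B$, so the claim proves the
converse statement. As $\mathcal T$ may contain any given $t$, both theorems
follow.
\end{proof}

\subsection{Properties of the limit}
Write $\ff=\mathcal S(B)$ and $T_tB=\ff(t,\cdot)-\ff(t,0)$.

\begin{Corollary}\label{cor:flow}
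\mbox{}
\begin{enumerate}
\item The maps $T_t$ preserve Wiener measure, and $T_{t+t'}=T_t\circ T_{t'}$
almost surely for all $t,t'\in\R$.
\item For $r>0$, the field $r^{-1}\ff(r^3t,r^2x)$ has the same law as $\ff$.
\item {\rm(Galilean symmetry.)} For $v\in\R$, the curve
$B^v(x)=(\partial_zE\,E^{-1})(x;v)$ is a standard Brownian motion, and almost
surely
\[
 \mathcal S(B^v)(t,x)=(\partial_z\Psi\,\Psi^{-1})(t,x-vt;v).
\]
\item The function $V(\xi)=\Ex|\ff(1,\xi)|^2$ is finite, and $V(0)>0$. For
every random frame, if $N\to\infty$ and $\cs j/(\ct N)^{2/3}\to\xi$, then
\[
 (\ct N)^{-1/3}f(N+j,N-j)\to\ff(1,\xi)
\]
in law and with all moments.
\end{enumerate}
\end{Corollary}
\begin{proof}
(1) Stationarity passes to the limit, so $\ff(t'+\cdot,\cdot)-\ff(t',0)$ has
the law of $\ff$. It is therefore almost surely the image under $\mathcal S$
of its own initial curve, which is $T_{t'}B$.

(2) By \eqref{eq:scaling}, $r^{-1}f_{r\e}(r^3t,r^2x)=f_\e(t,x)$.

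(3) The loops $E^v(x;z)=E(x;z+v)E(x;v)^{-1}$ solve \eqref{eq:E} for the curve
$B^v=\int\ad(E(\cdot\,;v))\circ dB$. The It\^o correction of this integral is
a sum of brackets $[e,e]=0$. Since $E(x;v)\in\SU$, it is a standard Brownian
motion. The loop $\Psi(t,x-vt;z+v)\Psi(t,x-vt;v)^{-1}$ satisfies (i)--(iii)
for $E^v$ at $(t,x)$, because $x-vt+t\re(z+v)=x+t\re z$. The assertion follows
from uniqueness.

(4) Only $V(0)>0$ remains to be shown. Suppose that $\ff(1,0)=0$ almost
surely. By stationarity $\ff(1,x)=B(x)$ for all $x$. Hence $\Psi(1,x)=AE(x)$,
where $A=\Psi(1,0)$ and $\partial_zA(0)=0$. Also $\mathcal S(B^v)(1,0)=0$
almost surely, and (3) turns this into
\[
 |(\partial_zA\,A^{-1})(v)|=|B^v(-v)|.
\]
As $v\downarrow0$, the left side is almost surely $O(v)$, while the right side
has the law of $\sqrt v\,|B(1)|$. This is impossible.
\end{proof}

\section{Examples}\label{sc:Exam}
Both examples are built by the following lemma. The argument, which flips the
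corners of a lattice path, is the one used for discrete wave maps in
\cite{BJ}.

\begin{Lemma}\label{lem:flip}
Suppose that the product of a $-$ step and an independent $+$ step has the
same law as the product in the opposite order. Suppose also that in either
order the product determines its factors up to
$(T_1,T_2)\mapsto(T_1k,k^{-1}T_2)$, $k\in G$. Then a random frame exists.
\end{Lemma}
\begin{proof}
Choose $F(0,0)$ as in (F3), and put independent steps along the zigzag
$n+m\in\{0,1\}$. Fill in the lattice square by square, on both sides. If $F$
is known along one of the two monotone paths around a square, factor the
product in the other order, with the ambiguity $k$ chosen independently and
uniformly. Given a product of two independent steps, the pair of factors is
uniform over this ambiguity. So flipping a corner preserves the property of
having independent steps. Every finite monotone path is part of a path
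obtained from the zigzag by finitely many flips, and (F1) follows.

The cosets $F(P)G$ are determined by the values on any translate of the
zigzag. The law of the increments is invariant under $F(P)\mapsto F(P)k_P$ for
$k_P\in G$. Hence this law is determined by its restriction to any such
translate, and (F1) gives (F2).
\end{proof}

\subsection{Random discrete pseudospherical surfaces}
Let $G=\Uo$, and let $a$ be as in \eqref{eq:step}. Comparing powers of
$\lambda$, we see that the equation
\[
 (1+\kappa\lambda^{-1}e)(1+\kappa\lambda e')
 =(1+\kappa\lambda\tilde e)(1+\kappa\lambda^{-1}\tilde e')\,k
\]
has the unique solution
\[
 k=(1+\kappa^2ee')(1+\kappa^2e'e)^{-1},\qquad
 \tilde e=e'k^{-1},\qquad\tilde e'=ek^{-1}.
\]
This map exchanges $e$ and $e'$ and rotates both by an angle which depends
only on the angle between them. So it preserves the uniform measure on the
torus. The opposite order is obtained by $\lambda\mapsto\lambda^{-1}$, and
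Lemma \ref{lem:flip} applies.

The edges of $f$ all have length $a_1$, and the four edges at $P$ are
orthogonal to $\ad(F(P;0))(i\sigma_3)$. So $f$ is a discrete pseudospherical
surface in the sense of \cite{BP}. The two positive half-axes form a monotone
path. By (F1), the angles $\alpha(n),\beta(m)$, $n,m\ge0$, of the normalized
potentials are independent and uniform. Up to a similarity, $f$ is therefore
on the quadrant $n,m\ge0$ the surface that the formula of \cite{Kob} produces
from such potentials.

\begin{Corollary}
For every $0<\kappa<1$, Theorem \ref{thm:limit} and Corollary
\ref{cor:flow}{\rm(4)} hold for random discrete pseudospherical surfaces, with
\[
 \cs=\frac{2\kappa^2}{3(1+\kappa^2)^2},\qquad
 \ct=\frac{4\kappa^2(1-\kappa^2)}{3(1+\kappa^2)^3}.
\]
\end{Corollary}

\subsection{The integrable Heisenberg chain}
Let $\tau>0$. The chain of Krajnik and Prosen \cite{KP} consists of unit
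vectors $S_j$, $j\in\Z$. One applies, alternately to all even and to all odd
pairs of neighbours, the map
\begin{equation}\label{eq:KP}
 S_1'=\frac{\varrho S_1+\tau^2S_2+\tau S_1\times S_2}{\varrho+\tau^2},\qquad
 S_2'=S_1+S_2-S_1',\qquad\varrho=\frac{1+S_1\cdot S_2}{2}.
\end{equation}
At infinite temperature the initial spins are independent and uniform in
$S^2$. Comparing powers of $\zeta$ shows that \eqref{eq:KP} is the unique
solution in unit vectors of
\[
 (\zeta^{-1}+\tau+S_1)(\zeta^{-1}-\tau+S_2)
 =(\zeta^{-1}-\tau+S_1')(\zeta^{-1}+\tau+S_2').
\]
The map rotates both spins about their sum, by an angle which depends only on
$\varrho$. So it is invertible and preserves the uniform measure on
$S^2\times S^2$. Normalize the factors to have determinant one and value $\id$
at $\zeta=0$. Then Lemma \ref{lem:flip} applies with
\[
 G=\SU,\qquad a(\zeta)=\arctan\frac{\zeta}{1-\tau\zeta},\qquad
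 a_1=1,\quad a_2=2\tau.
\]
The increments of $F(P;\zeta)F(P;0)^{-1}$ are the normalized factors above.
Thus the increments of $f$ along the successive zigzags are the spins at the
successive times. In particular $f(N,N)$ is the net spin that has crossed the
origin from right to left during $2N$ layers of \eqref{eq:KP}.

\begin{Corollary}
For every $\tau>0$, Theorem \ref{thm:limit} and Corollary
\ref{cor:flow}{\rm(4)} hold for the Krajnik--Prosen chain at infinite
temperature, with $\cs=2/3$ and $\ct=8\tau/3$.
\end{Corollary}

\begin{Remark}
By stationarity, the second difference in $j$ of $\Ex|f(N+j,N-j)|^2$ is twice
the space-time correlation of the spins of two-site cells. So the rescaled
spin correlation converges to $V''/2$ in the sense of distributions. We have
no closed formula for $V$, and we do not decide whether $V''$ is exactly the
KPZ two-point function, which fits the simulations in \cite{KP,Tak}. Quantum
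chains are not covered by our proof.
\end{Remark}

\appendix
\section{Products of independent steps}\label{sc:App}
We prove the four parts of Proposition \ref{prop:static}.

\subsection{Alignment}
We may assume $P\ne P'$. Separate the last step before $P'$, and write
\[
 F(P)^{-1}F(P')=T\,kgk',\qquad F(P')^{-1}F(P'')=T',\qquad
 g=\exp(a(\pm\zeta)i\sigma_1),
\]
with $T,k,k',T'$ independent. There are unit singular vectors $u,v$ of $T,T'$
such that $\|Tkgk'T'\|\ge\|T\|\,\|T'\|\,|u^*kgk'v|$. Hence
\[
 [P|P'|P'']_\zeta\le C-\log|u^*kgk'v|.
\]
If $G=\SU$, then $k'v$ is a uniform unit vector and part (1) follows. If
$G=\Uo$, then
\[
 |u^*kgk'v|=|c_{11}\omega\omega'+c_{12}\omega+c_{21}\omega'+c_{22}|,
\]
where $\omega,\omega'$ are independent and uniform on the unit circle. All
entries of $g$ are bounded away from zero, so $\max|c_{ij}|\ge c$. Apply twice
the elementary bound
$\Prob\big(|b\omega+b'|\le r\max(|b|,|b'|)\big)\le Cr$, valid for
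$(b,b')\ne0$. It gives $\Prob(|u^*kgk'v|\le cr^2)\le Cr$, which proves part
(1).

\subsection{Growth}
By part (1) and the symmetry $\zeta\mapsto-\zeta$, it suffices to consider a
product $T_n$ of $n$ independent $+$ steps. Up to a factor $2$, $\|T_n\|$ is
the maximum of $|T_nv|$ over two basis vectors. We expand in the size of the
disorder, in the manner of \cite{PF}.

Write $a(\zeta)=\alpha+ib$, so that $|b|$ is comparable to $|\im\zeta|$. As
the steps act one after another on $v$, its direction $X\in\C P^1=S^2$
performs a Markov chain. Call its transition operator $\mathcal P$. For a unit
vector $v$ with $X_1=v^*\sigma_1v$,
\[
 \log|e^{(\alpha+ib)i\sigma_1}v|=\tfrac12\log(\cosh2b-X_1\sinh2b)
 =-bX_1+b^2(1-X_1^2)+O(b^3).
\]
Averaging over $G$ removes the linear term. So the mean increment of $\log|v|$
has a Taylor expansion $\varphi\sim\sum_{k\ge2}b^k\varphi_k$, where the
$\varphi_k$ are polynomials on $S^2$ and $\varphi_2$ has mean $2/3$. Also
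$\mathcal P\sim\sum_kb^k\mathcal P_k$. The $\mathcal P_k$ map polynomials to
polynomials, because $e^{-b\sigma_1}$ acts by the flow of a polynomial vector
field.

The operator $\mathcal P_0$ preserves the spherical harmonics of each degree
$l\ge1$. On them it is zero if $G=\SU$. If $G=\Uo$, its norm there is
$|P_l(\cos2\alpha)|<1$, where $P_l$ is the Legendre polynomial. We can
therefore solve successively
\[
 (1-\mathcal P_0)\psi_k=\varphi_k+\sum_{i=1}^{k-2}\mathcal P_i\psi_{k-i}
 -\Gamma_k\qquad(2\le k<600)
\]
for polynomials $\psi_k$ and numbers $\Gamma_k$, both smooth in $\alpha$, with
$\Gamma_2=2/3$. Put $\psi=\sum b^k\psi_k$ and $\Gamma=\sum b^k\Gamma_k$. Then
\[
 \varphi+\mathcal P\psi-\psi=\Gamma+O(b^{600}).
\]
Hence $\log|T_nv|-n\Gamma$ is a martingale with increments $O(|b|)$, up to an
error $O(b^2+nb^{600})$. Azuma's inequality gives the bound in part (2).

In particular $\Gamma$ is, up to $O(b^{600})$, the Lyapunov exponent. That
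exponent is even in $b$, since $b\mapsto-b$ replaces $T_n$ by $(T_n^*)^{-1}$.
So $\Gamma=\frac23b^2(1+O(b^2))$. Finally, $b/\im\zeta$ is smooth and equals
$a_1+a_2\re\zeta+O(|\zeta|^2)$. This gives the stated form of $\Theta$.

\subsection{The maximal inequality}
For a step $g$ we have $gg^*=\cosh2b+ie\sinh2b$, and $\Ex e=0$. Let $T_j$ be
the product of the first $j$ steps of the path. Then
$\operatorname{tr}T_jT_j^*$ is a submartingale, with mean at most
$2\exp(Cj(\im\zeta)^2)$. It is also subharmonic in $\zeta$. Its average over
the concentric disc of radius $2r$ is a submartingale which bounds
$c\sup\|T_j\|^2$ over the given disc. Doob's inequality and the triangle
inequality prove part (3).

\subsection{Convergence of the initial data}
Put $\tilde F(P)=F(P;\zeta)F(P;0)^{-1}$. Across a step $\exp(a(\pm\zeta)e)k$
from $P$ to $P'$, with $S=\ad(F(P;0))e$, we have
\begin{equation}\label{eq:increment}
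 \tilde F(P)^{-1}\tilde F(P')=\cos\vartheta_\pm\,(1+S\tan\vartheta_\pm),
 \qquad f(P')-f(P)=\pm a_1S,
\end{equation}
where $\vartheta_\pm=a(\pm\zeta)-a(0)$. Along a monotone path the unit vectors
$S$ are martingale differences. Their conditional covariance is $\frac13I$ if
$G=\SU$. If $G=\Uo$ it is $\frac12(I-\nu\nu^t)$, where the unit normal $\nu$
performs an isotropic random walk on $S^2$ with step $2a(0)$. The correlations
of $\nu\nu^t$ decay geometrically, with ratio $P_2(\cos2a(0))$. So the time
average of the covariance tends to $\frac13I$, for every initial normal.

By the martingale central limit theorem, $f_\e(0,\cdot)$ converges to a
standard Brownian motion on $x\ge0$. The inverse of a step is again a step, so
the same holds on $x\le0$. The two halves are independent given $F(0,0)$, and
hence independent in the limit.

Now take $\zeta=\e z$, so that $\vartheta_\pm=\pm a_1\e z+O(\e^2)$. The product
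of the cosines in \eqref{eq:increment} tends to $\exp(-\frac32z^2|x|)$. The
product of the other factors solves a linear It\^o difference equation, driven
by the martingale $\sum S\tan\vartheta_\pm$. This martingale has jumps
$O(\e)$, and it differs from $zf_\e(0,\cdot)$ by a martingale of variance
$O(\e^2)$ on bounded intervals. Solutions of linear equations driven by
martingales with uniformly bounded jumps converge in law together with their
drivers \cite[Theorem 5.4]{KuP}. So, jointly for finitely many $z$, the limit
on $x\ge0$ solves
\[
 dE=zE\,dB-\tfrac32z^2E\,dx,
\]
which is the It\^o form of \eqref{eq:E}. The same holds in the reverse
direction on $x\le0$. By part (3) and Cauchy's estimates the convergence is
locally uniform in $z$. This proves part (4).

\end{document}
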